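\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\numberwithin{equation}{section}
\newcommand{\rr}{\mathbb{R}}
\newcommand{\ee}{\mathbf{e}}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\diag}{diag}

\title{Homoclinic orbits to relative equilibria of the $N$-body problem\\
via a saddle-focus-center tangle theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
For every $N\ge3$ we find an open set of positive masses, and a relative equilibrium of the planar Newtonian $N$-body problem, which has a homoclinic orbit for a dense subset of these masses. For $N=3$ it is Lagrange's equilateral solution. For all masses in the open set, the energy level of the relative equilibrium is chaotic and every nearby homographic solution has a homoclinic orbit. A relative equilibrium is never hyperbolic, so Devaney's saddle-focus theorem does not apply to it, and a homoclinic orbit has codimension two. We prove a forcing theorem which starts from Devaney's hypothesis in a restricted problem and assumes nothing about the perturbation except analyticity. The transverse homoclinic orbits validated by Kepley and Mireles James, and by Capi\'nski, Kepley and Mireles James, then give the result without further numerical work.
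\end{abstract}

\tableofcontents

\section{Introduction}

The simplest motions of $N$ gravitating bodies are the relative equilibria, in which the configuration turns as a rigid body. When one of them is unstable, it is natural to ask whether the bodies can leave the rigid rotation, make an excursion, and converge to it again. In a restricted problem, where the last body is massless, relative equilibria appear as libration points. These may be hyperbolic, and then a single such excursion can force chaos.

\begin{theorem}[Devaney \cite{D}]\label{thm:devaney}
Let a Hamiltonian system with two degrees of freedom have an equilibrium with eigenvalues $\pm\alpha\pm i\beta$, $\alpha,\beta>0$, and a homoclinic orbit to it which is transverse within the energy level. Then that level contains suspended Bernoulli shifts on any finite number of symbols.
\end{theorem}

Kepley and Mireles James \cite{KM} verified this hypothesis, with computer assistance, in the equilateral restricted four body problem with masses $0.5,0.3,0.2$. Together with Capi\'nski they later verified it at the point $L_4$ of the restricted three body problem with equal masses \cite{CKM}.

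Restricted problems are studied as models of the true problem, but this particular mechanism does not pass to the true problem by persistence. The configuration of a relative equilibrium can also move on Kepler ellipses of any eccentricity. These \emph{homographic solutions} contribute a pair of imaginary eigenvalues, which survives reduction by all symmetries. The stable and unstable manifolds then have dimension at most $2N-4$, in an energy level of dimension $4N-7$, and cannot meet transversally. Physically, the excursion of a light body leaves the heavy ones with a small eccentricity. Our main result is that long sequences of excursions can cancel this effect exactly.

\begin{theorem}[Homoclinic tangles in the $N$-body problem]\label{thm:main}
For every $N\ge3$ there are a nonempty open set $\mathcal U\subset(0,\infty)^N$ of masses and an analytic family of relative equilibria $O$ of the planar $N$-body problem with the following properties in the reduced phase space.
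\begin{itemize}
\item[(a)] For a dense set of masses in $\mathcal U$, there is an orbit homoclinic to $O$.
\item[(b)] For all masses in $\mathcal U$, the closure of the unstable manifold of $O$ contains a compact invariant set of positive topological entropy.
\item[(c)] For all masses in $\mathcal U$, every homographic solution generated by $O$ with sufficiently small positive eccentricity has a homoclinic orbit.
\end{itemize}
These orbits stay away from collisions. For $N=3$, $O$ is Lagrange's solution and $\mathcal U$ accumulates at $(\frac12,\frac12,0)$. For $N=4$, $\mathcal U$ accumulates at $(0.5,0.3,0.2,0)$.
\end{theorem}

In an inertial frame, the solution in (a) is asymptotic to the same rigid rotation in the past and in the future, up to a phase. We know of no earlier example of such a solution with all masses positive, for any $N$. Two features of the proof should be pointed out.

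\begin{itemize}
\item \textbf{No genericity assumption.} We do not need a Melnikov integral to be nonzero, and we vary nothing except the masses. If the eccentricity left by every excursion vanishes identically, the homoclinic orbits simply persist. Otherwise it has finite order in the small mass, and the argument works for any order.
\item \textbf{Twist from the saddle-focus.} By conservation of energy, the time spent near $O$ depends on the eccentricity. For long enough passages this dependence is of order one. It creates a blender, which is the source of the density in (a).
\end{itemize}

The theorem is perturbative in the light masses, and $\mathcal U$ is not explicit. It does not settle the question in \cite{KM} of finding tangles for all masses at which the restricted four body problem has a saddle-focus.

\subsection{The equations of motion}\label{sec:eq}

Take the gravitational constant equal to one. Given a relative equilibrium, the \emph{reduced problem} is obtained by removing translations, fixing the angular momentum at its value on that solution, and dividing by rotations. The relative equilibrium becomes a rest point. If the angular velocity is scaled to one, the homographic family accounts for the eigenvalues $\pm i$ \cite{MS}. We call the remaining eigenvalues the \emph{shape spectrum}.

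Let $N-1$ primaries with masses $m=(m_1,\dots,m_{N-1})$ and positions $\mathbf r_i$ form a relative equilibrium of angular velocity one. Assume that its shape spectrum avoids the imaginary axis, so that it continues analytically in $m$. The restricted problem has the Hamiltonian
\[
K_m(y)=\tfrac12|\mathbf v|^2-\mathbf r\times\mathbf v-U(\mathbf r),\qquad
U(\mathbf r)=\sum_i\frac{m_i}{|\mathbf r-\mathbf r_i|},\qquad y=(\mathbf r,\mathbf v).
\]
Its libration points are the critical points of $\Omega=\frac12|\mathbf r|^2+U$. If the Hessian of $\Omega$ at such a point has eigenvalues $\kappa_1,\kappa_2$, then those of the vector field solve
\begin{equation}\label{eq:char}
(\lambda^2-\kappa_1)(\lambda^2-\kappa_2)+4\lambda^2=0 .
\end{equation}

\begin{lemma}\label{lem:reduction}
Put $m_*=m_1+\dots+m_{N-1}$ and $\delta^2=m_Nm_*/(m_N+m_*)$. In suitable canonical coordinates, the reduced $N$-body problem is given by a Hamiltonian $H_{m,\delta}(y,x,z)$ which, on any compact collision-free set, is analytic in all variables and parameters for $\delta$ near zero. Moreover
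\begin{equation}\label{eq:product}
H_{m,0}=K_m(y)+Q_m(x)+\tfrac12|z|^2,\qquad z\in\rr^2,
\end{equation}
where $Q_m$ is a quadratic Hamiltonian whose eigenvalues form the shape spectrum of the primaries.
\end{lemma}

\begin{proof}
Use Jacobi coordinates in the frame attached to the first Jacobi vector, and write the last Jacobi vector and its momentum as $\mathbf r$ and $\delta^2\mathbf v$. Let $\mathcal H(J,w)$ be the reduced Hamiltonian of the primaries at angular momentum $J$, with the relative equilibrium at $(J_0,0)$. There $\partial_J\mathcal H=1$ and $\partial_w\mathcal H=0$. At total angular momentum $J_0$, the reduced $N$-body problem has Hamiltonian and symplectic form
\[
\mathcal H(J_0-\delta^2\,\mathbf r\times\mathbf v,\,w)+\tfrac12\delta^2|\mathbf v|^2-m_NU(\mathbf r,w),
\qquad \omega_w+\delta^2\,d\mathbf r\wedge d\mathbf v .
\]
Replace $w$ by $\delta w$, subtract $\mathcal H(J_0,0)$, and divide both expressions by $\delta^2$. The result is analytic, and at $\delta=0$ it is $K_m$ plus the quadratic part of $\mathcal H(J_0,\cdot)$. Split the latter into its hyperbolic part and its center part. The center part is positive because, at fixed angular momentum, Kepler ellipses have more energy than the circle.
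\end{proof}

We recall the closest earlier work. Moeckel \cite{Mo} constructed chaotic motions near Lagrange's homographic solutions in the opposite regime, with eccentricity close to one. Saddle-center loops in two degrees of freedom were studied by Lerman \cite{L} and by Mielke, Holmes and O'Reilly \cite{MHO}. In the restricted three body problem such loops occur for a sequence of mass ratios \cite{BGG}, with the help of reversibility. A saddle-focus-center also appears in the spatial restricted four body problem \cite{MM}, but there the invariant plane preserves the homoclinic orbits.

Blenders are due to Bonatti and D\'iaz \cite{BD}. The construction of symplectic blenders from translates of a hyperbolic map, which we use in Section~\ref{sec:blender}, is due to Nassiri and Pujals \cite{NP}. Guardia and Paradela \cite{GP} found a symplectic blender in the three body problem near parabolic infinity. The idea that symplectic blenders make saddle-center homoclinics persistent is due to Li and Turaev \cite{LT}, who work with perturbations of general symplectic maps. Here the family of Hamiltonians is prescribed, and for $N=3$ it has only two essential parameters.

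\subsection{The proof of Theorem \ref{thm:main}}

Let $\mathcal D$ be a connected open set of parameters $m$. Consider any real analytic family $H_{m,\delta}$, on an open subset of a standard symplectic vector space, of the form \eqref{eq:product} at $\delta=0$. The variable $x$ may be absent. Assume the following for $m\in\mathcal D$.
\begin{itemize}
\item[(H1)] $K_m$ has a saddle-focus and a transverse homoclinic orbit to it, both depending analytically on $m$. The eigenvalues are $\pm\alpha_1\pm i\beta_1$ with $\alpha_1,\beta_1>0$, and $\beta_1$ is not constant.
\item[(H2)] The eigenvalues of the quadratic Hamiltonian $Q_m$ satisfy $|\re\lambda|>\alpha_1$, except possibly for one analytic family of simple eigenvalues $\pm\alpha_2\pm i\beta_2$. If it is present, then $\alpha_2>\frac23\alpha_1$, $\beta_2>0$, and $\beta_2$ is not constant.
\end{itemize}
The saddle-focus continues to an equilibrium $O$ of $H_{m,\delta}$, and we normalize $H(O)=0$. By the Lyapunov center theorem, $O$ is surrounded by periodic orbits $\gamma_h$ of small energy $h>0$. In the $N$-body problem these are the homographic solutions.

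\begin{theorem}[Saddle-focus-center tangle theorem]\label{thm:forcing}
Assume (H1) and (H2). For a dense set of $m_0\in\mathcal D$ there are $h_0>0$ and a neighborhood $\mathcal V$ of $(m_0,0)$ such that, in $\mathcal V\cap\{\delta>0\}$,
\begin{itemize}
\item[(a)] $O$ has a homoclinic orbit for a dense set of parameters;
\item[(b)] for all parameters, $\overline{W^u(O)}$ contains a compact invariant set of positive entropy;
\item[(c)] for all parameters and all $0<h\le h_0$, the orbit $\gamma_h$ has a homoclinic orbit.
\end{itemize}
\end{theorem}

By Lemma~\ref{lem:reduction}, Theorem~\ref{thm:main} follows once we find primaries satisfying (H1) and (H2) for each $N$.

Section~\ref{sec:local} describes the two kinds of orbit segments which we glue together. Section~\ref{sec:maps} shows that, after rescaling, the return maps act on $z$ by arbitrary rigid motions and by a twist map. Section~\ref{sec:blender} builds a blender from these and proves a closing result. Section~\ref{sec:results} proves Theorem~\ref{thm:forcing} and checks its hypotheses, using two calculations placed in the appendices.

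\section{Pulses and passages}\label{sec:local}

Fix $m_0$ and any transverse homoclinic orbit $\Gamma$ to the saddle-focus of $K_{m_0}$. The parameters stay near $(m_0,0)$. We write $\lambda_k=\alpha_k+i\beta_k$ and $\rho(z)=\frac12(z_1^2+z_2^2)$. The standard basis of the $z$-plane is $\ee_1,\ee_2$, and $R_\theta=e^{\theta\mathbb J}$ is the rotation through $\theta$.

\subsection{Coordinates}

Make a linear symplectic change of variables, and then straighten the local stable and unstable manifolds. This gives coordinates $Y=(u,v,z)\in\rr^d\times\rr^d\times\rr^2$, analytic also in the parameters, in which $W^u_{\rm loc}=\{v=z=0\}$, $W^s_{\rm loc}=\{u=z=0\}$, and
\[
H=\langle Au,v\rangle+\omega\rho(z)+O(|Y|^3),
\]
\[
\dot u=Au+f_u,\qquad \dot v=-A^Tv+f_v,\qquad \dot z=\omega\mathbb Jz+f_z .
\]
Here the spectrum of $A$ lies in the right half-plane, $\omega=1+O(\delta)$, and $f=O(|Y|^2)$. At $\delta=0$ we choose the coordinates to respect the product \eqref{eq:product}. Then $A=A_K\oplus A_Q$, $f_z=0$, and $f_u,f_v$ are independent of $z$. Together with the invariance of the two manifolds, this gives
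\begin{equation}\label{eq:f}
\begin{gathered}
|f_v|\le C(|v|+|\delta||z|)|Y|,\qquad |f_z|\le C|\delta|(|u||v|+|z||Y|),\\
|f_v(u,v,z)-f_v(0,v,0)|\le C(|u||v|+|z||Y|),
\end{gathered}
\end{equation}
and the symmetric bounds for $f_u$.

\subsection{Pulses and the defect}

Choose points $(u^-,0,0)$ and $(0,v^+,0)$ of $\Gamma$ with $|u^-|,|v^+|<r$, where $r$ is a small constant. Through them take sections $\Sigma^-$ and $\Sigma^+$, defined by an affine equation in $u$ and in $v$ respectively. A \emph{pulse} is an orbit segment which follows $\Gamma$ from $\Sigma^-$ to $\Sigma^+$. Let $\tau_0$ be the duration of this segment on $\Gamma$.

At $(u^-,0,0)$ and $\delta=0$, the differential $dH$ is a nonzero form in $dv$ alone. So on $\Sigma^-\cap\{H=h\}$ one component of $v$ is determined by the other coordinates. Let $p\in\rr^{d-1}$ denote the remaining components of $v$. Define $q\in\rr^{d-1}$ from $u$ on $\Sigma^+$ in the same way. In the level $h=0$ we have
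\[
W^u_{\rm loc}\cap\Sigma^-=\{p=0,\ z=0\},\qquad W^s_{\rm loc}\cap\Sigma^+=\{q=0,\ z=0\}.
\]
By transversality of $\Gamma$ and hyperbolicity of $Q_m$, the pulses of a given small energy have analytic coordinates
\[
X=(p,z,q),
\]
where $p$ is read at the start and $z,q$ at the end. Let $z^-$ be the center coordinate at the start. At $\delta=0$ it is $R_{-t}z$, where $t$ is the duration of the pulse.

By the implicit function theorem there is a unique analytic $M(m,\delta)\in\rr^2$ such that the zero energy pulse $(0,M,0)$ has $z^-=0$. We call $M$ the \emph{defect} of $\Gamma$. It vanishes exactly when $\Gamma$ continues to an orbit homoclinic to $O$. In particular $M(m,0)=0$. If $\sigma\to0$, $(m,\delta)\to(m_0,0)$, $X,M=O(\sigma)$ and $h=O(\sigma^2)$, then
\begin{equation}\label{eq:pulse}
z=R_{\tau_0}z^-+M+o(\sigma).
\end{equation}
Let $u_*(m,\delta)$ be the initial $u$ and $v_*(m,\delta)$ the final $v$ of the pulse $(0,M,0)$.

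\subsection{Passages near the equilibrium}

Choose $a>\frac23\alpha_1(m_0)$ smaller than the real parts of all eigenvalues of $A$, and such that $2a$ is not one of these real parts. Fix $\chi$ with $\frac43<\chi<2a/\alpha_1(m_0)$. We study Shilnikov's boundary value problem \cite{S} on a time interval $[0,\tau]$, with $T=\re\tau$, in the limit
\begin{equation}\label{eq:regime}
\sigma\to0,\quad m\to m_0,\quad \delta T\to0,\quad T=O(|\log\sigma|),\quad e^{-aT}\le\sigma^\chi,\quad \im\tau=O(1).
\end{equation}
Complex data and parameters are allowed, so that Cauchy's estimates will control derivatives. Real analytic expressions such as $\rho(z)$ and $\re(ce^{-\lambda\tau})$ stand for their holomorphic extensions.

\begin{lemma}\label{lem:passage}
Let $v_0=v_*+O(\sigma)$, $u_1=u_*+O(\sigma)$ and $z_0=O(\sigma)$. There is a solution near $O$ with $v(0)=v_0$, $z(0)=z_0$ and $u(\tau)=u_1$. It is holomorphic in all the data, is real for real data, and satisfies
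\[
u(0)=o(\sigma),\qquad v(\tau)=o(\sigma),\qquad z(\tau)=R_\tau z_0+o(\sigma),
\]
\[
H=\Phi(\tau)+\rho(z_0)+o(\sigma^2),\qquad \Phi(\tau)=\langle Ae^{-A\tau}\hat u,\hat v\rangle .
\]
The vectors $\hat u,\hat v$ are analytic functions of $(m,\delta)$ only. At $\delta=0$ they are nonzero and lie in the plane of $A_K$.
\end{lemma}

\begin{proof}
Apply variation of constants along $[0,\tau]$, integrating $v,z$ forward and $u$ backward. In bounds, $t$ denotes the real part of time. The slope of the segment tends to zero, so the hyperbolic kernels are bounded by $C_0e^{-a_1t}$ with fixed $C_0$ and $a_1>a$. On functions of size $O(r)$ the integral operator has Lipschitz constant at most $Cr+O(\delta T)$ in the supremum norm. It is therefore a contraction.

Put $E(t)=e^{-at}+e^{-a(T-t)}+\sigma$. We claim that the operator preserves the set
\[
|v|\le2C_0re^{-at}+|\delta|^{1/2}\sigma E,\qquad
|u|\le2C_0re^{-a(T-t)}+|\delta|^{1/2}\sigma E,\qquad
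|z-R_{\omega t}z_0|\le\sigma .
\]
On this set $|Y|\le5C_0r$, $|Y|=O(E)$, and $|u||v|=O(e^{-aT}+\sigma E)$. Forward convolution with $e^{-a_1t}$ enlarges each of the weights $1$, $e^{-at}$ and $E$ by at most the factor $(a_1-a)^{-1}$. By \eqref{eq:f} and the smallness of $r$, the new $|v|$ is at most $C_0re^{-at}$, plus half of its assumed bound, plus $O(\delta\sigma E)$. The same argument applies to $u$. Finally $f_z=O(\delta(e^{-aT}+\sigma E))$ has integral $O(\delta\sigma)$. This proves the claim and the first three estimates. It also gives $z(t)=R_tz_0+o(\sigma)$ along the whole segment.

We evaluate $H$ at the midpoint. There $|Y|=O(E_*)$, where $E_*=E(T/2)=O(\sigma^{\chi/2})$. Note that $E_*^3=o(\sigma^2)$. Let $v^s(t)$ be the solution on $W^s_{\rm loc}$ with initial value $v_0$. The last bound in \eqref{eq:f} and the same convolution estimate give $v-v^s=O(e^{-aT}+\sigma E)$, which is $O(E_*^2)$ at the midpoint.

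Let $\Pi$ be the spectral projection of $A^T$ for the eigenvalues with real part less than $2a$. Since $f_v(0,v^s,0)=O(e^{-2at})$, variation of constants gives, in a thin sector about the positive axis,
\[
v^s(t)=e^{-A^Tt}\,V(v_0)+O(e^{-2at}),\qquad
V(v_0)=\Pi v_0+\int_0^\infty e^{A^Ts}\,\Pi f_v(0,v^s(s),0)\,ds .
\]
The function $V$ is analytic. With $\hat v=V(v_*)$ we obtain $v(\tau/2)=e^{-A^T\tau/2}\hat v+O(E_*^2)$. Likewise $u(\tau/2)=e^{-A\tau/2}\hat u+O(E_*^2)$. Substitution in $H$ proves the energy formula. At $\delta=0$ the solution starting at $v_*$ stays in the plane of $A_K$, and $\Pi$ is the identity on that plane. So $\hat v=v_*+O(|v_*|^2)$ is a nonzero vector of this plane, and the same holds for $\hat u$.
\end{proof}

Every open subset of $\mathcal D$ contains a smaller one on which
\begin{equation}\label{eq:alt}
\text{either }\alpha_2<\alpha_1\text{ throughout,}\quad\text{or all eigenvalues of }Q_m\text{ have }|\re\lambda|\ge\alpha_1\text{ throughout.}
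\end{equation}

\begin{lemma}\label{lem:Phi}
Suppose that \eqref{eq:alt} holds near $m_0$. In the limit \eqref{eq:regime}, with $\im m=O(1/T)$,
\[
\Phi(\tau)=\sum_k\delta^{j_k}\Big[\re\big(c_k(m_0)e^{-\lambda_k(m)\tau}\big)+o\big(|e^{-\lambda_k(m)T}|\big)\Big].
\]
The sum contains $k=1$, with $j_1=0$ and $c_1(m_0)\ne0$. It may also contain $k=2$. In that case $\alpha_2<\alpha_1$, $j_2\ge1$, and $c_2$ is an analytic function which is not identically zero.
\end{lemma}

\begin{proof}
If $\alpha_2<\alpha_1$, split off the invariant plane of $A$ which continues that of $\lambda_2,\bar\lambda_2$. It contributes $\re\big(c(m,\delta)e^{-(\lambda_2+O(\delta))\tau}\big)$, where $c$ is analytic and $c(m,0)=0$. Either $c\equiv0$, or $c=\delta^{j_2}(c_2(m)+O(\delta))$ with $c_2\not\equiv0$.

On the remaining block, which in the second case of \eqref{eq:alt} is all of $A$, we have $\|e^{-At}\|\le Ce^{-\alpha_1(m)t}$ for real $m$ and $\delta=0$. By Gronwall's inequality, this bound survives up to time $T$ under perturbations of size $O(1/T)$. So the block contributes its value at $\delta=0$ with an error $O(\delta T|e^{-\lambda_1T}|)$. That value is $\langle A_Ke^{-A_K\tau}\hat u,\hat v\rangle=\re(c_1e^{-\lambda_1\tau})$. Here $c_1\ne0$ because $A_K$ has no real eigenvector.
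\end{proof}

\subsection{Periodic orbits which are larger than the defect}

The orbits $\gamma_h$ fill a center manifold. Choose a coordinate $\zeta\in\rr^2$ on it with $H=\frac12|\zeta|^2$, and with $\zeta=z$ at $\delta=0$. Its strong unstable and stable fibers depend in a $C^2$ way on $\zeta$ and on the parameters \cite{HPS}. The pulses which start on the unstable fiber of $\zeta$, and those which end on the stable fiber of $\zeta'$, form graphs
\begin{equation}\label{eq:fibers}
(p,z)=\Theta^u(q,\zeta),\qquad (z,q)=\Theta^s(p,\zeta').
\end{equation}
We have $\Theta^u(0,0)=(0,M)$ and $\Theta^s(p,0)=0$. At $\delta=0$, $\Theta^u=(0,R_t\zeta)$ and $\Theta^s=(\zeta',0)$, where $t$ is the duration of the pulse. The next lemma is the classical area argument; compare \cite{McG,L}.

\begin{lemma}\label{lem:area}
There is $h_0>0$ such that, for parameters near $(m_0,0)$, the orbit $\gamma_h$ has a homoclinic orbit whenever $0<h\le h_0$ and $h\ge2|M|^2$.
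\end{lemma}

\begin{proof}
Solve the two equations \eqref{eq:fibers} together for $X=X(\zeta)$ and $\zeta'=S(\zeta)$. The map $S$ is $C^1$ close to a rotation, and $|S(0)|\le\frac32|M|<\sqrt{2h}$. Regard $X(\zeta)$ as the coordinates of a pulse of the fixed energy $h$. The end points of these pulses form a disk on which the symplectic form is an area form.

On this disk the curve $|\zeta|=\sqrt{2h}$ lies in $W^u(\gamma_h)$, and the curve $|S(\zeta)|=\sqrt{2h}$ lies in $W^s(\gamma_h)$. Each is homotopic to $\gamma_h$ within the corresponding Lagrangian manifold. By Stokes' theorem they enclose equal areas. Both enclose $\zeta=0$, so they intersect.
\end{proof}

\section{The rescaled return maps}\label{sec:maps}

In this section and the next we assume $M\not\equiv0$. Then $M=\delta^j(M_0(m)+O(\delta))$ with $j\ge1$ and $M_0\not\equiv0$. After an arbitrarily small change of $m_0$ we may assume \eqref{eq:alt} near $m_0$, and also
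\begin{equation}\label{eq:generic}
M_0(m_0)\ne0,\qquad c_k(m_0)\ne0,\qquad d\beta_k(m_0)\ne0,\qquad \beta_k(m_0)\notin\mathbb Q
\end{equation}
for the indices $k$ in Lemma~\ref{lem:Phi}. Rotate the $z$-plane so that $M_0(m_0)$ is a positive multiple of $\ee_1$. Choose a direction $\dot m$ along which the derivatives $\lambda_k'=\alpha_k'+i\beta_k'$ at $m_0$ have $\beta_k'\ne0$.

\subsection{The limiting energy equation}

Take \emph{any} sequence $(m_n,\delta_n)\to(m_0,0)$ with $\delta_n>0$, and energies $h_n=O(\delta_n^{2j})$. Define $T_n$ by
\[
\max_k\ \delta_n^{j_k}e^{-\alpha_k(m_n)T_n}=\delta_n^{2j}.
\]
Introduce local parameters $\nu=(\nu_1,\nu_2)$, $|\nu|\le1$, by
\[
m=m_n+\frac{\nu_1}{T_n}\dot m,\qquad \delta=\delta_ne^{\nu_2},\qquad
\sigma=|M_0(m_0)|\,\delta^j,\qquad h=h_ne^{2j\nu_2}.
\]
For $\tau=T_n+s$ with $s$ bounded, the conditions \eqref{eq:regime} hold with $|\sigma|$ in place of $\sigma$. From now on the coordinates $X$ of a pulse are measured in units of $\sigma$. Note that $M/\sigma\to\ee_1$.

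Pass to a subsequence along which $h/\sigma^2\to h_*$, $\tau_0+T_n\to\theta_*$ modulo $2\pi$, and the bounded numbers $\delta_n^{j_k-2j}e^{-\lambda_k(m_n)T_n}$ converge. By Lemma~\ref{lem:Phi}, uniformly for bounded complex arguments,
\[
\sigma^{-2}\Phi(T_n+s)\longrightarrow
\Psi(s,\nu)=\sum_ke^{(j_k-2j)\nu_2}\re\big(C_ke^{-\lambda_k'\nu_1-\lambda_ks}\big),
\]
where $\lambda_k=\lambda_k(m_0)$. At least one $C_k$ is nonzero, and $C_k\ne0$ implies $j_k<2j$. The limiting energy equation for a passage is
\begin{equation}\label{eq:limit}
\Psi(s,\nu)+\rho=h_* .
\end{equation}

Let $k$ be the index with the largest $\alpha_k$ among those with $C_k\ne0$. Its term dominates as $s\to-\infty$. More precisely, substitute $s=s'-\ell\pi/\beta_k$, divide by $(-1)^\ell e^{\alpha_k\ell\pi/\beta_k}$, and let the integer $\ell$ tend to infinity. Up to a nonvanishing factor, the limit equation is $\cos(\beta_ks'+\beta_k'\nu_1-\arg C_k)=0$. By Rouch\'e's theorem, on any bounded set of $\rho$ and for all large $\ell$, equation \eqref{eq:limit} has a simple root
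\begin{equation}\label{eq:roots}
s_\ell(\rho,\nu)=s^0-\ell\pi/\beta_k+\beta_*\nu_1+o(1),\qquad \beta_*=-\beta_k'/\beta_k\ne0 .
\end{equation}
Here $s^0$ is a real constant and $o(1)$ refers to $\ell\to\infty$. The root is holomorphic, and real for real arguments. Define
\[
F_\ell(z,\nu)=R_{\theta_*+s_\ell(\rho(z),\nu)}\,z+\ee_1 .
\]

\subsection{Realizable maps}

Let $F(z,\nu)$ be a smooth map from an open subset of $\rr^2\times\rr^2$ to $\rr^2$. We call $F$ \emph{realizable} if the following holds on each relatively compact part of its domain and for each $\varepsilon>0$. For all large $n$ there is a map $e$, defined for $|p|,|q'|\le1$ and with $\|e\|_{C^1}<\varepsilon$, such that
\begin{equation}\label{eq:cross}
(p',z',q)=(0,F(z,\nu),0)+e(p,z,q',\nu)
\end{equation}
implies that the pulse $X'=(p',z',q')$ lies on the forward orbit of the pulse $X=(p,z,q)$.

A limit of realizable maps, in $C^1$ on compact sets, is realizable. So is a composition. Indeed, given $(p,z,q'')$, the equation for the intermediate $q'$ is a contraction with constant $O(\varepsilon)$, and its solution is $O(\varepsilon)$ in $C^1$. If $F(\cdot,\nu)$ is a diffeomorphism, then \eqref{eq:cross} can be solved for $z$ in terms of $z'$. The definition is thus symmetric under reversal of time.

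\begin{lemma}\label{lem:realize}
The maps $F_\ell$ are realizable, by a single passage of duration $T_n+s_\ell+o(1)$. For every $\theta\in\rr$, the map
\[
G_\theta(z,\nu)=R_{\theta+\beta_*\nu_1}z+\ee_1
\]
is realizable.
\end{lemma}

\begin{proof}
Let $X,X'$ range over bounded complex sets. Apply Lemma~\ref{lem:passage}, taking $v_0,z_0$ from the end of $X$ and $u_1$ from the start of $X'$. The condition that the passage have energy $h$, divided by $\sigma^2$, converges to \eqref{eq:limit}. It therefore has a holomorphic solution $\tau=T_n+s_\ell+o(1)$.

The passage joins the two pulses if its initial $q$ agrees with that of $X$, and its final $p$ and $z$ agree with those at the start of $X'$. The omitted components of $u$ and $v$ then agree because the energies do. By Lemma~\ref{lem:passage} and \eqref{eq:pulse}, these conditions read
\[
(p',z',q)=(0,F_\ell(z,\nu),0)+o(1).
\]
The error is holomorphic in $(X,X',\nu)$, hence small in $C^1$. Solving for $(p',z',q)$ by contraction gives \eqref{eq:cross}.

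Since $\beta_k$ is irrational, the angles $\ell\pi/\beta_k$ are dense modulo $2\pi$. By \eqref{eq:roots}, each $G_\theta$ is a limit of maps $F_\ell$.
\end{proof}

Call a finite composition of maps $G_\theta$ a \emph{rigid word}. Rigid words do not depend on $\nu_2$. At $\nu_1=0$, a word of length $l$ has the form
\[
z\mapsto R_{\phi_0}z+\ee_1+R_{\phi_1}\ee_1+\dots+R_{\phi_{l-1}}\ee_1
\]
with arbitrary angles $\phi_i$. So \emph{every orientation preserving isometry of the plane is the value at $\nu_1=0$ of a rigid word}.

\begin{lemma}\label{lem:twist}
There are a realizable map $P$ and a point $z_*\ne0$ such that $P=R_{\vartheta(\rho(z),\nu_2)}z$ when $\nu_1=0$, and both partial derivatives of $\vartheta$ are nonzero at $(\rho(z_*),0)$.
\end{lemma}

\begin{proof}
Fix a large $\ell$, and follow $F_\ell$ by a rigid word which at $\nu_1=0$ is the translation by $-\ee_1$. Then $\vartheta=\theta_*+s_\ell$. From \eqref{eq:limit},
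\[
\partial_\rho\vartheta=-1/\partial_s\Psi\ne0,\qquad \partial_{\nu_2}\vartheta=-\partial_{\nu_2}\Psi/\partial_s\Psi .
\]
The function $\partial_{\nu_2}\Psi(s,0)=\sum_k(j_k-2j)\re(C_ke^{-\lambda_ks})$ is entire and not identically zero. Since $s_\ell$ varies with $\rho$, we can choose $z_*$ to avoid its zeros.
\end{proof}

\subsection{Transport of graphs}\label{sec:graphs}

An \emph{unstable graph} is a set of pulses $(p,z)=g(q)$, $|q|\le1$, where $g$ is $C^1$, $|p|\le1$ and $|Dg|\le1$. A \emph{stable graph} $(z,q)=g(p)$ is defined symmetrically.

Suppose that $F$ is realized with error $\varepsilon$ near an unstable graph $g$. For each $q'$, the $q$-component of \eqref{eq:cross} with $(p,z)=g(q)$ is a contraction in $q$. Its solution is $O(\varepsilon)$ in $C^1$. So the forward orbits of $g$ contain an unstable graph $g'$ with
\begin{equation}\label{eq:graph}
g'=\big(0,F(z_g,\nu)\big)+O(\varepsilon),\qquad Dg'=O(\varepsilon),
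\end{equation}
where $z_g$ is the $z$-component of $g(0)$. Suppose also that $g$ depends on a parameter, with derivative uniformly close to a constant $(0,I)$. Differentiating the same equations shows that the derivative of $g'$ is uniformly close to the constant given by the chain rule for $F$. Stable graphs are transported backward in the same way by $F^{-1}$.

\section{A blender and a closing result}\label{sec:blender}

Write $z=(\xi,\eta)$, and use maximum norms in this section. At $\nu=0$, the derivative of the iterate $P^l$ at $z_*$ has determinant one, and its norm tends to infinity with $l$. By the singular value decomposition, we can compose $P^l$ on both sides with rigid words to obtain a realizable map $B$ with
\[
B(0,0)=0,\qquad D_zB(0,0)=\diag(\Lambda,\Lambda^{-1}),\qquad \Lambda\ge4 .
\]
Choose $r_0$ so that $D_zB(\cdot,0)$ is within $1/100$ of this matrix for $|z|\le r_0$. Put $r_1=r_0/(8\Lambda)$. Let $B_b$ be $B$ followed by a rigid word which at $\nu_1=0$ is the translation by $b$. We let $b$ range over a finite net in $\{|b|\le r_0/4\}$. If the net is fine enough, then at $\nu=0$
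\begin{equation}\label{eq:cover}
\text{for each }|z|\le r_1\text{ there are }b,b'\text{ with }\ |B_b(z)|\le r_1/2,\quad |B_{b'}^{-1}(z)|\le r_1/2 .
\end{equation}

In the next proposition, $t=(t_1,t_2)$ is a parameter near zero, and either $\nu=t$ or $\nu=0$. In the first case let $c$ bound $|\partial_{\nu_l}B_b(z,0)|$ for all $b$, $l=1,2$, and $|z|\le r_0$. In the second case put $c=0$.

\begin{prop}\label{prop:closing}
There is $\varepsilon>0$ with the following property. Fix $n$ such that all the maps $B_b$ are realized with error $\varepsilon$. Let $g^u(q,t)$ and $g^s(p,t)$ be $C^1$ families of unstable and stable graphs. Suppose that at $t=0$ both graphs have $C^1$ norm at most $\varepsilon$, and that $\partial_{t_l}g^u$ and $\partial_{t_l}g^s$ are within $\varepsilon$ of constants $(0,I_l)$ and $(J_l,0)$.

Then there are $C^1$ functions $\varphi^u(t),\varphi^s(t)$ which vanish at $t=0$ and satisfy there
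\begin{equation}\label{eq:jet}
|\partial_{t_l}\varphi^u-I_l^\xi|\le2c+2|I_l^\eta|+\tfrac14,\qquad
|\partial_{t_l}\varphi^s-J_l^\eta|\le2c+2|J_l^\xi|+\tfrac14 .
\end{equation}
If their differentials at $0$ are independent, then for some arbitrarily small $t$ an orbit leads from $g^u(\cdot,t)$ to $g^s(\cdot,t)$.
\end{prop}

\begin{proof}
First let $t=0$. By \eqref{eq:cover} and \eqref{eq:graph}, we can choose $b_0,b_1,\dots$ in turn so that all successive images of $g^u$ lie in $\{|z|\le r_1\}$. By compactness there is an infinite chain of pulses $X_0,X_1,\dots$ in this set, with $X_0$ on $g^u$, whose $i$th step satisfies \eqref{eq:cross} for $B_{b_i}$. In the same way there is a backward infinite chain ending on $g^s$, with a word $\dots,b_{-2},b_{-1}$.

Now keep these words fixed and let $t$ vary. Put $N_b=B_b-\diag(\Lambda,\Lambda^{-1})z$. For small $t$ and $|z|\le r_0$ we have $|N_b|\le r_0/3$ and $|D_zN_b|\le1/50$. The equations of a chain are
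\begin{equation}\label{eq:chain}
\begin{aligned}
\xi_i&=\Lambda^{-1}\big(\xi_{i+1}-N^\xi_{b_i}(z_i,\nu)-e_i^\xi\big), & q_i&=e_i^q,\\
\eta_{i+1}&=\Lambda^{-1}\eta_i+N^\eta_{b_i}(z_i,\nu)+e_i^\eta, & p_{i+1}&=e_i^p,
\end{aligned}
\end{equation}
where $e_i$ is the error for $B_{b_i}$, evaluated at $(p_i,z_i,q_{i+1},\nu)$.

For the forward word, require in addition that $(p_0,\eta_0)$ equal the corresponding components of $g^u(q_0,t)$. The right-hand sides then define a map of the box $\{|z_i|\le r_0,\ |p_i|,|q_i|\le1\}\subset\ell^\infty$ into its interior. For small $\varepsilon$ its Lipschitz constant is at most $\frac13$. It is $C^1$, since only finitely many functions occur in it. So it has a unique fixed point, which is $C^1$ in $t$. Define the mismatch in the remaining component,
\[
\varphi^u(t)=g^{u,\xi}(q_0,t)-\xi_0 .
\]
At $t=0$ the fixed point is the chain found above, so $\varphi^u(0)=0$. Its $t_l$-derivative there has norm at most $\frac32(c+|I_l^\eta|+O(\varepsilon))$. This gives the first bound in \eqref{eq:jet}. For the backward word, prescribe the final $(\xi,q)$ by $g^s$, and let $\varphi^s$ be the mismatch in $\eta$. The second bound follows in the same way.

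Finally consider the finite word $b_0,\dots,b_{k-1},b_{-k},\dots,b_{-1}$, with both boundary conditions. The same contraction gives a solution, with mismatches $\varphi^u_k,\varphi^s_k$ at its two ends. Equations \eqref{eq:chain} couple only neighboring indices, and for $k$ steps from either end they agree with those of the corresponding infinite problem. Hence
\[
(\varphi_k^u,\varphi_k^s)=(\varphi^u,\varphi^s)+O(3^{-k}),
\]
uniformly on a fixed neighborhood of $t=0$. If $0$ is a nondegenerate zero of the limit, then by the Brouwer degree $(\varphi^u_k,\varphi^s_k)$ has zeros tending to $0$. At such a zero the finite chain starts on $g^u$ and ends on $g^s$.
\end{proof}

\section{Results}\label{sec:results}

\subsection{Proof of Theorem \ref{thm:forcing}}

We first record how entropy is obtained. Fix finitely many large indices $\ell$, and then take $\sigma$ small. By \eqref{eq:roots}, the corresponding passage times lie in disjoint intervals whose mutual distances stay bounded as $\sigma\to0$. Suppose that $W^u_{\rm loc}$ can be transported indefinitely within a bounded set of rescaled pulses, with at least two choices of $\ell$ at every step. We claim that (b) follows.

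By compactness, every infinite sequence of choices is followed by an orbit in $\overline{W^u(O)}$. Two such orbits whose choices differ within the first $k$ steps separate by a fixed distance within time $O(k)$. Indeed, while they stay close they cross $\Sigma^\pm$ at nearly equal times. At the first different choice, one of them would then pass near $(u^-,0,0)$ twice within a bounded time, which is impossible since $\Gamma$ is not periodic. The closure of the union of these forward orbits is thus a compact, forward invariant set of positive entropy. Its maximal invariant subset has the same entropy.

Now let $\mathcal D'\subset\mathcal D$ be any nonempty open set. We find a suitable $m_0\in\mathcal D'$.

\subsubsection*{Case 1: some defect is not identically zero}

Suppose that for some $m\in\mathcal D'$, some transverse homoclinic orbit of $K_m$ has $M\not\equiv0$. Use this orbit, and choose $m_0\in\mathcal D'$ as in \eqref{eq:generic}. If the theorem fails at $m_0$, there is a sequence $(m_n,\delta_n)\to(m_0,0)$ with $\delta_n>0$ along which one of the following holds:
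\begin{itemize}
\item $(m_n,\delta_n)$ is not in the closure of the set of parameters with an orbit homoclinic to $O$;
\item (b) fails;
\item $\gamma_{h_n}$ has no homoclinic orbit, for some $0<h_n\le h_0$.
\end{itemize}
In the last case $h_n<2|M|^2$ by Lemma~\ref{lem:area}. In the other two put $h_n=0$. Sections~\ref{sec:maps} and~\ref{sec:blender} apply to a subsequence, and we exclude each possibility for large $n$.

\medskip\noindent\emph{Homoclinic orbits to $O$.} Take $t=\nu$. The pulses starting on $W^u_{\rm loc}$ form an unstable graph which tends to $(p,z)=(0,\ee_1)$, in $C^1$ with respect to $(q,\nu)$. Those ending on $W^s_{\rm loc}$ form the stable graph $(z,q)=(0,0)$.

By Lemma~\ref{lem:twist}, the length of $\partial_{\nu_2}P^l(z_*,0)$ tends to infinity with $l$. Fix $l$ such that this length $L$ is at least $2c+2$. Transport the unstable graph by a rigid word taking $\ee_1$ to $z_*$, then by $P^l$, and then by a rigid word which takes $P^l(z_*,0)$ to $0$ and turns the above vector into $(L,0)$. Since rigid words do not depend on $\nu_2$, the resulting family $g^u$ has $I_2=(L,0)$. Its $I_1$ is some fixed vector.

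The word $G_\pi^2$ is the identity at $\nu_1=0$, and $G_\pi^2(0,\nu)=\ee_1-R_{\beta_*\nu_1}\ee_1$. Transport the stable graph backward by $G_\pi^{2l'}$. The resulting family $g^s$ has $J_1=(0,l'\beta_*)$ and $J_2=0$. For large $n$, Proposition~\ref{prop:closing} applies and gives
\[
|\partial_{t_1}\varphi^u|\le C_1,\qquad |\partial_{t_2}\varphi^u|\ge1,\qquad
|\partial_{t_1}\varphi^s|\ge l'|\beta_*|-2c-1,\qquad |\partial_{t_2}\varphi^s|\le2c+1,
\]
where $C_1$ depends on neither $l'$ nor $n$. Choose $l'$ large before choosing $n$. Then the two differentials are independent. So $O$ has a homoclinic orbit for some parameters arbitrarily close to $(m_n,\delta_n)$.

\medskip\noindent\emph{Entropy.} Take $\nu=0$ and use the Euclidean norm for $z$. Choose twelve large indices $\ell$ such that the maps $F_\ell$ are within $1/100$ of $G_{k\pi/6}$, $k=0,\dots,11$, on $|z|\le3$. If $|z|\le2$, at least two of the twelve rotations bring $z$ within an angle $\pi/6$ of $-\ee_1$. For these,
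\[
|G_{k\pi/6}(z)|^2\le|z|^2+1-\sqrt3\,|z|<1.6 .
\]
By \eqref{eq:graph}, $W^u_{\rm loc}$ can be transported indefinitely within $\{|z|\le2\}$, with two choices at every step. This proves (b).

\medskip\noindent\emph{Homoclinic orbits to $\gamma_{h_n}$.} Again take $\nu=0$, and measure $\zeta,\zeta'$ in units of $\sigma$. The fibers \eqref{eq:fibers} converge in $C^1$ to
\[
(p,z)=(0,\ee_1+R_{\tau_0}\zeta),\qquad (z,q)=(\zeta',0).
\]
Let $\zeta(t_1)$ and $\zeta'(t_2)$ run with unit speed around the circle of radius $\sqrt{2h_n}/\sigma$, starting on the positive $\xi$-axis. Their positions and velocities at $t=0$ converge as $n\to\infty$. Transport the first family forward by a rigid word, chosen so that the limiting position becomes $0$ and the limiting velocity becomes $\ee_1$. Transport the second backward so that they become $0$ and $\ee_2$. Then $I_1=\ee_1$, $J_2=\ee_2$, $I_2=J_1=0$ and $c=0$.

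By \eqref{eq:jet}, the entries of $D(\varphi^u,\varphi^s)(0)$ are within $\frac14$ of those of the identity matrix, so it is invertible. Proposition~\ref{prop:closing} gives an orbit from $W^u(\gamma_{h_n})$ to $W^s(\gamma_{h_n})$, at the parameter $(m_n,\delta_n)$ itself. This finishes Case~1.

\subsubsection*{Case 2: all defects vanish identically}

Suppose that for every $m\in\mathcal D'$, every transverse homoclinic orbit of $K_m$ has $M\equiv0$. Choose $m_0\in\mathcal D'$ near which \eqref{eq:alt} holds. Then (a) holds for all nearby parameters, and (c) follows from Lemma~\ref{lem:area}.

For (b), let $\sigma\to0$ be a free scale, define $T$ by $e^{-\alpha_1(m_0)T}=\sigma^2$, and restrict the parameters to $|m-m_0|,|\delta|<\sigma^3$. The term $k=2$ of Lemma~\ref{lem:Phi} is now negligible. Along a subsequence, the proof of Lemma~\ref{lem:realize} realizes the maps $z\mapsto R_{\theta_*+s_\ell(\rho(z))}z$ in the zero energy level. The errors are uniformly small, and analytic in $(m,\delta)$, on this parameter set. Fix two large indices $\ell$ and then a small $\sigma$.

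We claim that every finite word in these two indices transports $W^u_{\rm loc}$ to an unstable graph $g$ with $z_g=0$. For the empty word this says that $M=0$. Suppose it holds for some word. Then $|z|\le1$ on its graph, so a further step is possible, and it gives a graph $g'$ which is analytic in $(m,\delta)$. At $\delta=0$ we have $z=0$ on all of $W^u(O)$. The point $q=0$ of $g'$ then belongs to a homoclinic orbit of $K_m$, which is transverse because $g'$ is a graph over $q$. By assumption this orbit continues to a homoclinic orbit for all $(m,\delta)$ near $(m_0,0)$. The continuation lies on $g'$, which is an open piece of $W^u(O)$ in the section. So $z_{g'}=0$ near $(m_0,0)$, and by analyticity on the whole parameter set.

This proves the claim. Both choices are therefore available at every step, and (b) follows. \qed

\subsection{Verification of the hypotheses}\label{sec:verify}

We use two published computer assisted results.
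\begin{itemize}
\item \cite[Theorem 3]{CKM}: in the planar circular restricted three body problem with equal masses, $L_4$ has a transverse homoclinic orbit.
\item \cite[Theorem 1.2, Propositions 2.2 and 2.3]{KM}: in the equilateral restricted four body problem with masses $(0.5,0.3,0.2)$, the libration point near $(0.9271,0.2177)$ is a saddle-focus with a transverse homoclinic orbit. Its eigenvalues have $\alpha_1\in(0.862,0.863)$ and $\beta_1\in(0.991,0.992)$.
\end{itemize}
Both orbits continue analytically to nearby masses. We also recall the shape spectrum of Lagrange's solution \cite{MS}. With total mass one and $S=m_1m_2+m_1m_3+m_2m_3>1/27$, it is $\pm\alpha\pm i\beta$, where
\begin{equation}\label{eq:routh}
\alpha^2=\tfrac14\big(\sqrt{27S}-1\big),\qquad \beta^2=\tfrac14\big(\sqrt{27S}+1\big).
\end{equation}
For $m_3=0$ these are the eigenvalues at $L_4$ and $L_5$.

\subsubsection*{Three bodies}
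Two primaries have empty shape spectrum, so (H2) is vacuous. Near equal masses, (H1) follows from \cite{CKM} and \eqref{eq:routh}. The continuation of $L_4$ is Lagrange's solution.

\subsubsection*{Four bodies}
For the primaries of \cite{KM} we have $S=0.31$. So $\alpha_2>0.68>\frac23\alpha_1$, and $\beta_2$ is not constant, by \eqref{eq:routh}. Thus (H2) holds for nearby masses. Appendix~\ref{app:beta} shows that $\beta_1$ is not constant, which gives (H1).

\subsubsection*{Five or more bodies}
Start from two primaries with masses $1-\mu$ and $\mu$, where $\mu$ ranges over a short compact interval with right end point $\frac12$. Appendix~\ref{app:cluster} adds $N-3$ arbitrarily light primaries near $L_5$. The resulting shape spectrum consists of one quadruple arbitrarily close to that of $L_5$, and of eigenvalues whose real parts exceed that of $L_4$ in absolute value by a fixed amount.

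The homoclinic orbit to $L_4$ does not pass through the position of $L_5$, since by the Jacobi integral it would be at rest there. It therefore persists, as a transverse homoclinic orbit, when the light primaries are added. Both $\beta_1$ and $\beta_2$ are uniformly close to the function in \eqref{eq:routh}, so each takes different values at the two ends of the interval. Hence (H1) and (H2) hold on a connected neighborhood of this arc of masses.

In each case Lemma~\ref{lem:reduction} and Theorem~\ref{thm:forcing} apply. The map $(m,\delta)\mapsto(m,m_N)$ is a diffeomorphism for small $\delta>0$. All the orbits constructed stay in a compact collision-free set. This proves Theorem~\ref{thm:main}. \qed

\section{Conclusions}

Devaney's hypothesis in a restricted problem has consequences for the unrestricted one, even though hyperbolicity and transversality are both lost in the passage. Beyond that hypothesis, Theorem~\ref{thm:forcing} asks only for information about eigenvalues. Any future proof of tangles for a range of masses of the primaries will therefore enlarge $\mathcal U$, wherever (H1) and (H2) hold.

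We have not decided which of the two cases of the proof occurs. We expect Case~1 with $j=1$, and a validated evaluation of one integral along the orbit of \cite{KM} could confirm this for four bodies. Two harder questions remain. One is whether Lagrange's circular solution has homoclinic orbits when all three masses are comparable. The other is what happens when the primaries have imaginary shape eigenvalues, since each such pair raises the codimension by two.

\appendix

\section{The frequency of the four body saddle-focus is not constant}\label{app:beta}

Fix an equilateral triangle $\mathbf r_1,\mathbf r_2,\mathbf r_3$ of side one, take total mass one, and put $d_i=|\mathbf r-\mathbf r_i|$. The point $\mathbf r$ is a libration point exactly when
\[
\sum_im_i(1-d_i^{-3})(\mathbf r-\mathbf r_i)=0 .
\]
Let $w_i(\mathbf r)$ be its barycentric coordinates. The numbers
\[
\tilde m_i(\mathbf r)=w_i\prod_{k\ne i}(1-d_k^{-3})
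\]
solve this linear equation. They are analytic on the plane minus the three vertices, which is connected. Put $\tilde m=\sum_i\tilde m_i$.

At the libration point of \cite{KM} the distances are close to $1.38$, $0.76$ and $0.68$, so none equals one. There the solution is unique up to scale, and $m_i=\tilde m_i/\tilde m$. Every nearby $\mathbf r$ is thus the continued libration point for the nearby masses $\tilde m_i(\mathbf r)/\tilde m(\mathbf r)$.

Suppose that $\beta_1$ is constant. By \eqref{eq:char}, the Hessian $D^2\Omega=\mathrm{Id}+\sum_im_iD^2(1/d_i)$ then satisfies
\[
\big(\operatorname{tr}D^2\Omega+4\beta_1^2-4\big)^2=4\det D^2\Omega
\]
on an open set of $\mathbf r$. After multiplication by $\tilde m^2$ this is an analytic identity, so it also holds at the centroid. There $\tilde m\ne0$, the masses are equal, and $D^2\Omega=\kappa\,\mathrm{Id}$ with $\kappa=1+\frac32\sqrt3$. The identity forces $\beta_1^2=1$ or $\beta_1^2=1-\kappa<0$. Both contradict $\beta_1\in(0.991,0.992)$.

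\section{Adding light primaries}\label{app:cluster}

We add bodies one at a time, as in Xia \cite{X}. Suppose that a relative equilibrium has hyperbolic shape spectrum, and has a marked hyperbolic libration point with Hessian eigenvalues $\kappa_1>\kappa_2>0$. Place a small mass $\varepsilon$ there. Lemma~\ref{lem:reduction} and the implicit function theorem give a new relative equilibrium, which we scale to angular velocity one. As $\varepsilon\to0$, its shape spectrum tends to the union of the old one and the roots of \eqref{eq:char}.

Let $\mathbf r_\varepsilon$ be the position of the new body. The new effective potential is $\varepsilon/|\mathbf r-\mathbf r_\varepsilon|$ plus a function with a critical point at $\mathbf r_\varepsilon$, and this function tends to the old $\Omega$. Put $\mathbf r=\mathbf r_\varepsilon+\varepsilon^{1/3}(x_1,x_2)$ in principal axes, subtract a constant, and divide by $\varepsilon^{2/3}$. The limit is
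\[
\tfrac12(\kappa_1x_1^2+\kappa_2x_2^2)+(x_1^2+x_2^2)^{-1/2}.
\]
It has a nondegenerate critical point at $(0,\kappa_2^{-1/3})$, with Hessian eigenvalues $\kappa_1-\kappa_2$ and $3\kappa_2$. Its continuation is the next marked point.

Start with $L_5$ at equal masses, where $(\kappa_1,\kappa_2)=\frac34(3,1)$. In units of $\frac34$, the successive limiting pairs are
\[
(3,1),\ (3,2),\ (6,1),\ (5,3),\ (9,2),\ \dots
\]
By induction they consist of positive integers, exactly one of which is divisible by $3$. So the two entries are never equal, and the larger is at least $3$. Their sum increases at each step. Consequently every pair after the first has $\kappa_2\ge\frac34$ and a strictly larger value of $\sqrt{\kappa_1}+\sqrt{\kappa_2}$ than the first.

The roots of \eqref{eq:char} are
\[
\lambda=\pm\tfrac12\sqrt{(\sqrt{\kappa_1}+\sqrt{\kappa_2})^2-4}\ \pm\ \tfrac12\sqrt{(\sqrt{\kappa_1}-\sqrt{\kappa_2})^2-4}.
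\]
For the first pair they are nonreal, with real parts $\pm\alpha$ where $\alpha^2=\frac14(\frac32\sqrt3-1)<\frac25$. For any later pair, nonreal roots have $|\re\lambda|>\alpha$ by this formula. Real roots have $\lambda^2>\kappa_2\ge\frac34>\alpha^2$ by \eqref{eq:char}. So every marked point is hyperbolic, and the construction can be repeated any finite number of times. The inequalities are strict. They therefore persist for $\mu$ near $\frac12$ and for successively small enough added masses, which gives the spectrum used in Section~\ref{sec:verify}.

\end{document}
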